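\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\cM}{\overline{\mathbb M}}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aaff}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
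\newcommand{\Gm}{\mathbb G_{\rm m}}
\newcommand{\GL}{\mathrm{GL}_2}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\git}{/\!/}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\age}{age}

\begin{document}

\title[The Hassett--Keel program in genus two]{The importance of being a ribbon\\
{\small The Hassett--Keel program for pointed curves of genus two}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We carry out the Hassett--Keel program for $\oM_{2,n}$, for every $n$ and every value of the parameter. Each log canonical model is the \emph{projective good moduli space} of an explicit stack of Gorenstein curves, which need not be reduced, and we find all the critical values. For $n\geq15$, the same method describes the \emph{canonical model} of $\cM_{2,n}$ as a moduli space of pointed curves.
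\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Algebraic geometers like to believe that a natural birational model of a moduli space is again a moduli space. For curves this belief has been fully confirmed in few cases, and this paper adds an infinite family of them. The titles are borrowed from Wilde and Shakespeare; the tools, from Igusa, Knudsen and Mumford.

Let $\cM_{g,n}$ be the coarse space of the stack $\oM_{g,n}$ of stable pointed curves. The motivating problem is due to Hassett and Keel \cite{Has}.

\begin{question}[informal]\label{q:informal}
Is the canonical model of $\cM_{g,n}$ a moduli space of curves?
\end{question}

Their program approaches it through the log canonical models of $K+\alpha\delta+(1-\alpha)\psi$, as $\alpha$ decreases from $1$. These are known to be modular for all $g$ and $n$ when $\alpha>2/3-\epsilon$ \cite{HH1,HH2,AFS}. In genus one Smyth completed the program for every $n$ \cite{Smy}, and Battistella, Di Lorenzo and Pernice have placed his spaces within a classification of all proper good moduli spaces of pointed Gorenstein curves \cite{BDP}. In higher genus, as far as we know, the program has been completed only for $(g,n)=(2,0),(2,1),(3,0),(4,0)$ \cite{Has,FG,HL,ADLW}.

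We treat $g=2$ and all $n$. Write
\[K+\alpha\delta+(1-\alpha)\psi=(2-\alpha)L(s),\qquad L(s)=(10-s)\lambda-\delta+\psi,\qquad s=\frac{7-10\alpha}{2-\alpha},\]
and set $\cM_{2,n}(s)=\Proj\bigoplus_m H^0(\oM_{2,n},mL(s))$. We allow every $s\in\QQ$. Let $\Gcal_{2,n}$ be the stack of Gorenstein curves of genus two with $n$ distinct smooth markings and ample log canonical bundle, which are either reduced or \emph{tailed ribbons}. The latter are obtained by attaching rational curves to the double line $z^2=0$ in $\PP(1,1,3)$; see Definition~\ref{def:G}. The line bundle $L(s)$ extends uniquely to $\Gcal_{2,n}$, where it defines a notion of semistability. The next question was raised in \cite[\S6.3]{AHL}; for reduced curves it is \cite[Question 1.1]{TV}.

\begin{question}[formal]
Is $\cM_{2,n}(s)$ the good moduli space of the stack of $L(s)$-semistable curves?
\end{question}

Our first main result gives a positive answer.

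\begin{theorem}[Theorems \ref{thm:HK} and \ref{thm:table}]
For every $n\geq0$ and $s\in\QQ$, the $L(s)$-semistable curves form an open substack $\oM_{2,n}(s)\subset\Gcal_{2,n}$, described by an explicit list of inequalities. Its good moduli space is the projective variety $\cM_{2,n}(s)$.
\end{theorem}

\begin{corollary}[Corollary \ref{cor:walls}]
Let $n\geq3$. The stack $\oM_{2,n}(s)$ is non-empty if and only if $s\leq n/2$, and it changes exactly at
\[s=-1,\ 0,\ \tfrac14,\ \tfrac13,\ \tfrac23,\ \tfrac43,\qquad\text{and}\qquad s=\tfrac j2\quad(2\leq j\leq n).\]
In particular, for $n\geq7$ the critical values of $\alpha$ in $[0,1]$ are
\[\tfrac9{11},\ \tfrac7{10},\ \tfrac23,\ \tfrac{19}{29},\ \tfrac{17}{28},\ \tfrac59,\ \tfrac12,\ \tfrac8{17},\ \tfrac38,\ \tfrac4{15},\ \tfrac17,\ 0.\]
\end{corollary}

The values $19/29$, $17/28$ and $5/9$ were predicted in \cite{AFSGm}. The ribbons cannot be dispensed with: for reduced curves the answer to the formal question is negative (Remark~\ref{rmk:ribbons}).

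The variety $\cM_{2,n}$ is of general type exactly when $n\geq15$ \cite{BM}. Our second main result answers Question~\ref{q:informal} for all these $n$. We know of no earlier modular description of the canonical model of any $\cM_{g,n}$ of general type.

\begin{theorem}[Theorem \ref{thm:canonical}]
For $n\geq15$, the canonical model of $\cM_{2,n}$ is the good moduli space of a stack of reduced, canonically polarised Gorenstein curves of genus two with $n$ points. The points may collide or be singular, subject to explicit bounds.
\end{theorem}

Here is the idea. Knudsen's stabilisation makes $\Gcal_{2,n}$ projective over $\Gcal_{2,0}$. In turn $\Gcal_{2,0}=[W/\GL]$, where $W$ is obtained by adding a divisor to the space of binary sextics. Geometric invariant theory does not apply directly to $W$, but the quotient $W\git\SL$ turns out to be projective over an affine space. We therefore divide in two stages, first by $\SL$, relative to $W\git\SL$, and then by $\Gm$. The crux is that $L(s)$ is ample on the intermediate quotient, and not only relatively ample (Proposition~\ref{prop:nef}).

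Battistella \cite{Bat} constructed proper Deligne--Mumford stacks of reduced Gorenstein curves of genus two for every $n$, by singling out one marking. Tailed ribbons come from his work with Carocci \cite{BC}, who suggested that they should yield symmetric models, and asked where those would sit in the Hassett--Keel program. Other models have been constructed for $n=2$ in \cite{JP}, and for curves with singularities up to $A_5$ in \cite{GMP}.

\subsection*{Was AI involved?\nopunct}
Yes: this paper was written by an AI system. No proof relies on machine computation.

\subsection*{Notation and conventions}
We work over $\CC$. A \emph{curve} is a projective Gorenstein scheme of pure dimension one with $h^0(\OO)=1$. We write line bundles additively, and take section rings in sufficiently divisible degrees. The Hodge bundle is $\EE$ and $\lambda=\det\EE$. On $\oM_{2,n}$, the class $\delta_{0,S}$ is that of rational tails marked by $S$, the class $\delta_1$ is pulled back from $\oM_2$, and $\omega_i$ is the pullback of the cotangent class from $\oM_{2,\{i\}}$. We use the standard relations
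\begin{equation}\label{eq:relations}
K=13\lambda-2\delta+\psi,\qquad \delta_{\rm irr}=10\lambda-2\delta_1,\qquad\psi_i=\omega_i+\sum_{S\ni i}\delta_{0,S}.
\end{equation}

\section{Preliminaries on good moduli spaces}

Let $\Theta=[\Aaff^1/\Gm]$, and let $\pi$ be the coordinate on $\Aaff^1$. A \emph{test configuration} for a point $x$ of a stack $\Xcal$ is a map $\Theta\to\Xcal$ sending $1$ to $x$. Gluing it to the constant family gives a map $\PP^1\to\Xcal$. The \emph{weight} $\mu(L)$ of a line bundle is its degree on this $\PP^1$; it depends only on the action of $\Gm$ on the fibre of $L$ over $0$. The point $x$ is \emph{$L$-semistable} if $\mu(L)\geq0$ for all its test configurations. If $\Xcal=[Z/G]$, these are given by the one-parameter subgroups under which $x$ has a limit.

We use the Hilbert--Mumford criterion in its relative form \cite[Corollary 1.1]{GHH}, and the fact that good quotients are good moduli spaces \cite[\S13]{Alp}.

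\begin{theorem}\label{thm:GIT}
Let $Z\to A$ be a projective morphism to an affine scheme of finite type, equivariant for a reductive group $G$, and let $L$ be ample and linearised. A point of $[Z/G]$ is $L$-semistable if and only if some invariant section of a positive multiple of $L$ is non-zero there. The semistable locus has good moduli space $\Proj\bigoplus_mH^0(Z,mL)^G$. This is projective over $A\git G$, and $L$ descends to an ample $\QQ$-line bundle on it.
\end{theorem}

\begin{lemma}\label{lem:lift}
Let $Z\to Q$ be a good quotient of schemes of finite type by a reductive group $G$. Any map from a smooth projective curve to $Q$ lifts to $[Z/G]$ after a finite cover.
\end{lemma}
\begin{proof}
After a finite cover there is a lift on an open set. By the valuative criterion for good moduli spaces \cite[Theorem A.8]{AHLH}, it extends over each missing point after a further finite extension of the function field. On a Galois cover dominating these extensions it extends over every point.
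\end{proof}

\section{Preliminaries on Gorenstein curves of genus two}

\subsection{Adding markings}
Let $\Vcal_n$ be the stack of curves of genus two with $n$ distinct smooth markings, whose sum $\Sigma$ makes $\omega(\Sigma)$ ample. The next statement is Knudsen's for nodal curves \cite{Knu}; see \cite{LP,Per} for other singularities. We need it for non-reduced curves too, so we include a proof.

\begin{proposition}\label{prop:knudsen}
The stack $\Vcal_{n+1}$ is the universal curve over $\Vcal_n$. If $(X',\Sigma',p')$ corresponds to $(X,\Sigma,p)$, there is a morphism $\nu\colon X'\to X$ with
\begin{equation}\label{eq:crepant}
\omega_{X'}(\Sigma')=\nu^*\omega_X(\Sigma).
\end{equation}
On a geometric fibre, $\nu$ is an isomorphism if $p$ is smooth and unmarked. Otherwise it contracts one copy of $\PP^1$, which contains $p'$. In particular, $X'$ is reduced if and only if $X$ is.
\end{proposition}

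\begin{proof}
\step{Stabilisation}
Let $p$ be a section of a family $X\to T$ in $\Vcal_n$, with ideal $\Ical$. Put
\[\Kcal=\operatorname{coker}\bigl(\OO\to\Ical^\vee\oplus\OO(\Sigma)\bigr),\qquad X'=\PP(\Kcal).\]
We claim that $X'$ is a flat Gorenstein family, compatible with base change, with disjoint smooth sections lifting $\Sigma$ and $p$; that \eqref{eq:crepant} holds; and that $R\nu_*\OO=\OO$ and $R\nu_*\OO(1)=\Kcal$. Near $\Sigma$ the family is smooth and this is the classical case \cite[\S2]{Knu}. So we work away from $\Sigma$, where $\Kcal=\Ical^\vee$.

By duality for the section $p$, the complex $R\mathcal Hom(\Ical,\OO)=\Ical^\vee$ is an extension of a line bundle on $p$ by $\OO$, compatible with base change. Locally it is generated by $1$ and one further element $g$, and its symmetric algebra is $\OO[u,v]/(av-g(a)u:a\in\Ical)$. A relation of degree $j+1$ has the form $\sum_{i=0}^j(a_iv-g(a_i)u)v^iu^{j-i}$. If it is divisible by $u$, then $a_j=0$, and it is $u$ times a relation. Hence $u$ is a non-zero-divisor, and $\Sym^j\Kcal/u\Sym^{j-1}\Kcal\simeq\OO_p$ for $j\geq1$. Thus $X'$ is flat, and $p'=\{u=0\}$ is a section which is a relative Cartier divisor, so it lies in the smooth locus. Descending induction on $j$ gives $R\nu_*\OO(j)=\Sym^j\Kcal$ for $j\geq0$, and then $R\nu_*\OO(-1)=\Ical$.

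Locally $X'$ is closed in $\PP^1_X$. Therefore:
\begin{itemize}
\item[$(*)$] a map of complexes on $X'$ is an isomorphism if it becomes one under both $R\nu_*$ and $R\nu_*(-\otimes\OO(1))$.
\end{itemize}
Consider the map $\OO\to\nu^!\OO$ adjoint to $R\nu_*\OO=\OO$. By Grothendieck duality, the two functors turn it into the identity of $\OO$ and an endomorphism of $\Ical^\vee$ fixing $1$. The latter is the identity, as $\Ical^\vee$ has no sections supported on $p$. So $\nu^!\OO=\OO$, which proves \eqref{eq:crepant} and the claim. The fibre of $\nu$ over $p$ is a line precisely when $\Kcal$ needs two generators there, and \eqref{eq:crepant} shows that $\omega(\Sigma'+p')$ is ample.

\step{Contraction}
Take a geometric point $(X',\Sigma',p')$ of $\Vcal_{n+1}$ such that $\Ncal=\omega(\Sigma')$ is not ample. Then $\Ncal$ has degree zero on the component $R$ containing $p'$. Let $R^c$ be the residual subscheme and $D=R\cap R^c$. Since $X'$ is Gorenstein, the ideals of $D$ in $R$ and in $R^c$ are $\omega_R\otimes\omega_{X'}^{-1}$ and $\omega_{R^c}\otimes\omega_{X'}^{-1}$. Hence $2p_a(R)-2+\deg D+\#(\Sigma'\cap R)=0$, so $R\simeq\PP^1$ and $\deg D\leq2$.

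If $\deg D=1$, the maximal ideal of $R^c$ at $D$ is a canonical module, so $R^c$ is smooth there, and we are in the classical case. If $\deg D=2$, let $X$ be obtained from $R^c$ by pinching $D$ to a point. The Mayer--Vietoris sequence gives $R\nu_*\OO=\OO$, so $R\nu_*\omega_{X'}=\omega_X$. A trivialisation of $\omega_{X'}$ on $R$ extends to a neighbourhood of $R$, so $\omega_X$ is invertible.

In all cases $\Ncal$ is the pullback of an ample line bundle under a contraction with $R\nu_*\OO=\OO$. Thus $H^1(m\Ncal)=0$ for $m\gg0$. In a family, the relative $\Proj$ of the section ring of $\Ncal$ is therefore flat and commutes with base change. It defines $\nu\colon X'\to X$ with $X$ in $\Vcal_n$, a section $p=\nu(p')$, and $R\nu_*\OO=\OO$.

\step{The constructions are inverse}
Contraction undoes stabilisation by \eqref{eq:crepant}. Conversely, let $\nu$ be a contraction. Then $R\nu_*\OO(-p')=\Ical$ and $R\nu_*\OO(-\Sigma')=\OO(-\Sigma)$. Duality and the exact sequence
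\[0\to\omega\to\omega(p')\oplus\omega(\Sigma')\to\omega(\Sigma'+p')\to0\]
give $R\nu_*\omega(\Sigma'+p')=\omega_X\otimes\Kcal$. The bundle $\omega(\Sigma'+p')$ is relatively generated, because $\Ncal$ descends to $X$ and $R^1\nu_*\OO=0$. We obtain a finite map $\phi\colon X'\to\PP(\Kcal)$ respecting the sections, and $\OO\to\phi_*\OO$ is an isomorphism by $(*)$.
\end{proof}

\subsection{Unmarked curves}
We call $Y\in\Vcal_0$ a \emph{sextic} if $\omega_Y$ is globally generated. It is then a flat double cover of $\PP^1$, with equation $z^2=f(x_0,x_1)$, where $x_0,x_1$ is a basis of $H^0(\omega_Y)$. Sextics form an open substack isomorphic to $[\Aaff^7/\GL]$, with $f\in\Sym^6\EE\otimes(\det\EE)^{-2}$ \cite{AV}. The \emph{ribbon} is the sextic with $f=0$.

A reduced curve of genus two without separating nodes has globally generated $\omega$ \cite[Theorem D]{Cat}. So a reduced $Y\in\Vcal_0$ is either a sextic or a \emph{dumbbell}: the union of two integral curves $E_0,E_1$ of genus one, meeting in a node.

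\begin{definition}\label{def:G}
Let $\Gcal_{2,0}\subset\Vcal_0$ be the open substack of sextics and dumbbells, and let $\Gcal_{2,n}\subset\Vcal_n$ be its preimage under the forgetful map. The non-reduced curves in $\Gcal_{2,n}$, namely those over the ribbon, are called \emph{tailed ribbons}.
\end{definition}

Automorphisms of sextics and dumbbells act faithfully on $H^0(\omega)$. Hence $\Gcal_{2,0}=[W/\GL]$, where the frame bundle $W$ of $\EE$ is an algebraic space. It is smooth, and it is the disjoint union of $\Aaff^7$ and the smooth irreducible divisor $\Delta$ of dumbbells, whose class is $\delta_1$.

To study $\Delta$, consider the family in $\PP(1,1,2,3)$ given by
\begin{equation}\label{eq:chart}
x_0x_1=ty,\qquad z^2=y^3+\sum_{j=0,1}\bigl(c_{j2}x_j^2y^2+c_{j4}x_j^4y+c_{j6}x_j^6\bigr),
\end{equation}
over the affine space $U$ with coordinates $t,c_{ji}$. The Poincar\'e residue identifies $\OO(1)$ with $\omega$, so we get a map $U\to W$. For $t=0$ we have dumbbells, and $t$ is the smoothing parameter of the separating node. For $t\neq0$, with the residue suitably scaled by a constant, we have the sextic $f=F/t=(tz)^2$, where
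\begin{equation}\label{eq:F}
F=(x_0x_1)^3+\sum_j\bigl(t\,c_{j2}x_j^2(x_0x_1)^2+t^2c_{j4}x_j^4(x_0x_1)+t^3c_{j6}x_j^6\bigr).
\end{equation}
The map $U\to W$ is equivariant for the normaliser $N$ of the diagonal torus. Explicitly, passing to the basis $\pi^{-a}x_0,\pi^{-b}x_1$ leaves $y$ and $z$ unchanged, and acts by
\begin{equation}\label{eq:action}
t\mapsto\pi^{-a-b}t,\qquad c_{0i}\mapsto\pi^{ia}c_{0i},\qquad c_{1i}\mapsto\pi^{ib}c_{1i}.
\end{equation}
The Weierstrass normal form gives $[\Delta/\GL]=[\Aaff^4/N]$, where $\Aaff^4=\{t=c_{02}=c_{12}=0\}$.

Let $I_2$ be the quadratic invariant of binary sextics. It does not vanish at $x_0^3x_1^3$.

\begin{lemma}\label{lem:affine}
There is a homogeneous $\SL$-invariant $I$ of even degree, divisible by $I_2$ and non-zero at $x_0^3x_1^3$, such that $P=\Delta\cup\{I\neq0\}$ is an affine open subscheme of $W$. Moreover, $\GL\times U\to W$ is smooth and surjective near $\Delta$.
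\end{lemma}
\begin{proof}
The $\SL$-orbit of $x_0^3x_1^3$ is closed, and its stabiliser is the diagonal torus. By reductivity, the equivariant map from this orbit to quadratic forms given by $x_0^3x_1^3\mapsto x_0x_1$ extends to a covariant $\ell$. Taking a homogeneous component and rescaling, we may assume that $\ell$ is homogeneous. Put $q=x_0x_1+\frac t3(c_{02}x_0^2+c_{12}x_1^2)$. Modulo $t^2$ we have $F\equiv q^3$, and $q$ is an $\SL$-translate of $x_0x_1$. Therefore
\[\ell(F)=t\ell_0x_0^2+\ell_*x_0x_1+t\ell_1x_1^2,\qquad\ell_j\equiv c_{j2}/3,\quad\ell_*\equiv1\pmod t.\]
Let $U'\subset U$ be the affine $N$-scheme defined by $\ell_0=\ell_1=0$ and $\ell_*I_2(F)\neq0$. Its divisor $t=0$ is the $\Aaff^4$ above. The map from the affine scheme $\GL\times^NU'$ to $W$ thus identifies $\{t=0\}$ with $\Delta$, and it is \'etale there.

For $t\neq0$, formula \eqref{eq:F} parametrises all sextics $f$ with a non-zero coefficient of $x_0^3x_1^3$, and the equations of $U'$ say that $x_0,x_1$ are the roots of $\ell(f)$. So $\{t\neq0\}$ maps isomorphically to the locus where $I_2(f)\operatorname{disc}(\ell(f))\,(f,\ell(f)^3)_6\neq0$. Here $(\ ,\ )_6$ is the invariant pairing on sextics. Let $I$ be the square of this product. Our map is \'etale and injective, hence an open immersion onto $P$.
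\end{proof}

\begin{remark}\label{rmk:roots}
Consider a family over a discrete valuation ring whose generic fibre is a sextic $f$ and whose special fibre is a dumbbell. After a base change it is of the form \eqref{eq:chart}. Hence, in any basis of $\EE$, the form $tf$ is integral and reduces to the cube of a quadratic form with distinct roots. The Newton polygon of \eqref{eq:F} shows moreover that the roots of $f$ fall into two triples, and that \emph{the roots in each triple are congruent modulo $t$}.
\end{remark}

\begin{proposition}\label{prop:base}
There is a good quotient $W\to B$ by $\SL$, and a finite morphism $B\to\Aaff^4\times\PP^1$. The group $\Gm=\GL/\SL$ acts compatibly on $\Aaff^4$, with no non-constant invariants. The map to $\PP^1$ is given by the rational function $I_2$, and $\OO_{\PP^1}(1)$ pulls back to $\OO(2\Delta)$.
\end{proposition}
\begin{proof}
Let $A$ be the ring of invariants of binary sextics. By Igusa \cite{Igu}, its even part is a polynomial ring $A_0=\CC[I_2,\varphi_4,\varphi_6,\chi_{10}]$, where $\varphi_4,\varphi_6,\chi_{10}$ and $\chi_{12}=I_2\chi_{10}$ are Siegel modular forms of the indicated weights. The restrictions of $\varphi_4,\varphi_6,\chi_{12}$ to products of elliptic curves are algebraically independent: up to constants, they are the tensor squares of the two Eisenstein series and of the discriminant.

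Blow up $\Aaff^4=\Spec\CC[\varphi_4,\varphi_6,\chi_{10},\chi_{12}]$ along $\chi_{10}=\chi_{12}=0$, and let $B$ be the normalisation of the result in the fraction field of $A$. The two charts of the blow-up are $\Spec A_0$ and $\Spec A_1$, where $A_1=\CC[\varphi_4,\varphi_6,\chi_{12},u]$ and $u=1/I_2$. Over the first lies $\Spec A=\Aaff^7\git\SL$. Its complement $D\subset B$ is the preimage of $\{u=0\}$.

Let $v$ be the valuation of $\Delta$. By \eqref{eq:F} we have $v(u)=2$, so the centre of $v$ on $\Spec A_1$ is the divisor $u=0$. The Galois involution of $A$ over $A_0$ is induced by an element of $\GL$, so it preserves $v$. Hence $D$ is irreducible, and its valuation is proportional to $v$.

If $I$ has degree $2j$, then $I/I_2^j$ is a non-zero constant along $\Delta$, hence along $D$. Its non-vanishing locus over $\Spec A_1$ is the affine open set $D\cup\Spec A[1/I]$. By normality, the coordinate ring of this set is $\{h\in A[1/I]:v(h)\geq0\}$, which is $\OO(P)^{\SL}$. So the good quotients of $\Aaff^7$ and $P$ glue to $W\to B$. Finally, the polar divisor of $I_2$ is $2\Delta$, and it is disjoint from the zero divisor.
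\end{proof}

In particular $W$ is a separated scheme, $B$ is projective over $\Aaff^4$, and $\delta_1$ descends to an ample $\QQ$-line bundle on $B$.

\section{Construction of projective good moduli spaces}

The goal of this section is the following.

\begin{theorem}\label{thm:HK}
The $L(s)$-semistable locus $\oM_{2,n}(s)\subset\Gcal_{2,n}$ is open. It has a projective good moduli space, which is $\cM_{2,n}(s)$, and $L(s)$ descends to an ample $\QQ$-line bundle on it.
\end{theorem}

We deduce it from a more general statement, which we shall use again in the last section.

\begin{definition}
Let $\Xcal\to\Gcal_{2,0}$ be a projective morphism. A relatively ample line bundle $H$ on $\Xcal$ is \emph{admissible} if $H\cdot C\geq0$ for every smooth projective curve $C\to\Xcal$ such that $\omega_{Y/C}$ is nef on the total space of the induced family $Y\to C$.
\end{definition}

\begin{theorem}\label{thm:master}
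Let $H$ be admissible, and let $L=H+r\delta_1-s\lambda$ with $r,s\in\QQ$ and $r>0$. The $L$-semistable locus of $\Xcal$ is open, and it has the projective good moduli space $\Proj\bigoplus_mH^0(\Xcal,mL)$. The bundle $L$ descends to an ample $\QQ$-line bundle on it.
\end{theorem}

Write $\Xcal=[Z/\GL]$, with $Z$ projective over $W$. Apply Theorem~\ref{thm:GIT} to $\SL$ and $H$ over the affine open subsets of $B$. We obtain an open set $Z'\subset Z$ and a good quotient $Z'\to Q$. The scheme $Q$ is projective over $B$, and $H$ descends to a relatively ample $\QQ$-line bundle on it. To understand $H$ on the remaining curves of $Q$, we need a dichotomy.

\begin{lemma}\label{lem:dichotomy}
Let $C\to[W/\SL]$ be a map from a smooth projective curve, inducing a non-constant map to $B$. Then the generic fibre of $Y\to C$ is a sextic $f$, and one of the following holds:
\begin{enumerate}
\item[(i)] $\omega_{Y/C}$ is nef;
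\item[(ii)] $\EE$ has a line subbundle $M$ of positive degree, and a local generator $x_0$ of $M$ satisfies $x_0^3\mid f$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:base} the map $C\to\PP^1$ is non-constant. So the generic fibre is a sextic with $I_2(f)\neq0$. The expression $\zeta=I_2(f)\,f(x_0,x_1)$ is a section of $6\omega$ over the locus of sextics. In the family \eqref{eq:chart} it equals $I_2(F)z^2$, so it is regular on all of $Y$.

Suppose that $\omega\cdot\Gamma<0$ for an integral curve $\Gamma\subset Y$, which must dominate $C$. Then $\zeta$ vanishes on $\Gamma$, so $\Gamma$ lies over a root of $f$. The map $\EE\to\omega|_\Gamma$ is non-zero, so $\EE$ is not nef. As it has rank two and degree zero, it has a line subbundle $M$ of positive degree. The map $M\to\omega|_\Gamma$ vanishes for degree reasons, and therefore $x_0\mid f$.

Complete $x_0$ to a local basis, and write $f=\sum f_ix_0^ix_1^{6-i}$. We know that $f_0=0$. We claim that $f_1$ and $f_2$ are regular. This needs checking only where $t=0$. There, by Remark~\ref{rmk:roots} and after a base change, $tf$ is an integral multiple of $x_0(x_0-r_1x_1)(x_0-r_2x_1)$ with $t\mid r_1,r_2$. So $t$ divides $tf_1$ and $tf_2$, as claimed. Now $f_1$ is a global section of $M^{-4}$, so it vanishes. Then $f_2$ is a global section of $M^{-2}$, so it vanishes too.
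\end{proof}

\begin{proposition}\label{prop:nef}
The bundle $H$ has non-negative degree on every complete curve in $Q$. Consequently, $H+r\delta_1$ is ample on $Q$ for every $r>0$.
\end{proposition}
\begin{proof}
The second assertion follows from the first, because $Q$ is projective over $\Aaff^4$ and $H+r\delta_1$ is ample for $r\gg0$.

For the first, we may assume that the curve is not contracted in $B$. By Lemma~\ref{lem:lift}, a finite cover of it lifts to a map $C\to[Z'/\SL]$. In case (i) of Lemma~\ref{lem:dichotomy} we conclude by admissibility. In case (ii) we degenerate $\EE$ to $M\oplus M^{-1}$, in the spirit of \cite{CH}.

\step{Degenerating the unmarked family}
Let $\mathcal E$ be the bundle on $C\times\Aaff^1$ with local bases $\pi^{-1}x_0,\pi x_1$. It has trivial determinant, and it restricts to $M\oplus M^{-1}$ over $\pi=0$. In these bases the coefficients of $f$ are $\pi^{2i-6}f_i$, and they are regular in $\pi$ because $x_0^3\mid f$. We thus have a map to $[W/\SL]$, with Hodge bundle $\mathcal E$, away from the finitely many points $t=\pi=0$. The induced map to $B$ is defined everywhere, and $W\to B$ is affine. So our map extends to $C\times\Aaff^1$ by Hartogs' lemma.

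\step{Degenerating the curve}
The pullback of $\Xcal$ to $C\times\Aaff^1$ is a projective scheme over it, with a section over $\pi\neq0$. The closure of this section is flat over $\Aaff^1$. Its fibre over $0$ consists of a section $C_0$ over $C$, with multiplicity one, and of curves contracted in $C$. Since $H$ is relatively ample, $H\cdot C\geq H\cdot C_0$.

\step{Untwisting}
Let $\mathbb T\subset\SL$ be the diagonal torus. In bases adapted to $M\oplus M^{-1}$, a general point of $C_0$ is the limit of the corresponding point of $C$ under the one-parameter subgroup $(a,b)=(1,-1)$. So $C_0$ maps to the fixed locus $Z^{\mathbb T}$, and the map does not depend on the adapted basis. We obtain a morphism $\gamma\colon C\to Z^{\mathbb T}$, with
\[H\cdot C_0=\deg\gamma^*H+\mu\deg M,\]
where $\mu$ is the weight of $H$ along that one-parameter subgroup. We have $\mu\geq0$, because the points of $Z'$ are semistable for $\SL$. The family defined by $\gamma$ has trivial Hodge bundle, and it induces the same map to $B$ as before. It is therefore in case (i) of Lemma~\ref{lem:dichotomy}, and $\deg\gamma^*H\geq0$ by admissibility.
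\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:master}]
On $Q$ the bundle $\lambda$ is a character of $\Gm$. By Proposition~\ref{prop:nef}, $L$ is therefore an ample linearised $\QQ$-line bundle on $Q$. By the construction of $Q$, for $m$ sufficiently divisible,
\[H^0(Q,mL)^{\Gm}=H^0(Z,mL)^{\GL}=H^0(\Xcal,mL).\]
Apply Theorem~\ref{thm:GIT} to $Q\to\Aaff^4$. The semistable locus $Q^{ss}$ has the good quotient $\Proj\bigoplus_m H^0(\Xcal,mL)$, which is projective because $\Aaff^4\git\Gm$ is a point. The preimage $Z^{ss}\subset Z'$ of $Q^{ss}$ has the same good quotient by $\GL$. It remains to see that $Z^{ss}$ is the $L$-semistable locus.

At a point of $Z^{ss}$ some section in $H^0(\Xcal,mL)$ is non-zero, so the point is $L$-semistable. Conversely, let $x\in Z$ be $L$-semistable. The bundles $\lambda$ and $\delta_1$ have weight zero along one-parameter subgroups of $\SL$, so $x\in Z'$. Let $q\in Q$ be its image, and let $q_0$ be the limit of $q$ under a one-parameter subgroup of $\Gm$. Choose an invariant affine neighbourhood of $q_0$ in $Q$. It contains $q$, and its preimage in $Z'$ is affine. By Theorem~\ref{thm:GIT}, this preimage carries a $\GL$-invariant section of some $mL$ that is non-zero at $x$. The section descends, so the weight of $L$ at $q_0$ is non-negative. Hence $q\in Q^{ss}$.
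\end{proof}

We now turn to $\Gcal_{2,n}$, which is flat and projective over $\Gcal_{2,0}$ by Proposition~\ref{prop:knudsen}. Given a family $X$ in $\Gcal_{2,n}$, let $X_i$ be the family obtained by keeping the first $i$ markings, so that $X_0=Y$. Let $\Ncal_i$ be its log canonical bundle. By \eqref{eq:crepant} and adjunction,
\begin{equation}\label{eq:N}
\Ncal_i=\nu^*\Ncal_{i-1}+p_i,\qquad\Ncal_i|_{p_i}=0.
\end{equation}
Let $\psi^{(i)}$ be the restriction of $\Ncal_{i-1}$ to the image of $p_i$, and put $H_n=\sum_{i=1}^n\psi^{(i)}$.

\begin{lemma}\label{lem:admissible}
The line bundle $H_n$ is admissible.
\end{lemma}
\begin{proof}
Consider a family over a smooth projective curve with $\Ncal_0$ nef. By \eqref{eq:N} and induction, $\Ncal_i$ has non-negative degree on every curve other than $p_i$, and degree zero on $p_i$. So every $\Ncal_i$ is nef, and every $\psi^{(i)}$ has non-negative degree.

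In particular $\psi^{(n)}$ is nef on the fibres over $\Gcal_{2,0}$. It is also ample relative to $\Gcal_{2,n-1}$. By induction on $n$, the bundle $jH_{n-1}+\psi^{(n)}$ is ample on these fibres for $j\gg0$. Adding $(j-1)\psi^{(n)}$, we see that $H_n$ is ample on them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HK}]
The complement of $\oM_2$ in $\Gcal_{2,0}$ consists of sextics with a triple root and of cuspidal dumbbells, so it has codimension two. The stack $\Gcal_{2,n}$ is flat over $\Gcal_{2,0}$ with Gorenstein fibres, and the preimage of $\oM_2$ is $\oM_{2,n}$. Hence $\Gcal_{2,n}$ is normal and irreducible, and $\oM_{2,n}$ has a complement of codimension two. On $\oM_{2,n}$ we have $H_n=\sum\omega_i+\sum(|S|-1)\delta_{0,S}$, so \eqref{eq:relations} gives
\[L(s)=H_n+\delta_1-s\lambda.\]
The right-hand side is thus the unique extension of $L(s)$ to $\Gcal_{2,n}$, and it has the same section ring. We conclude by Lemma~\ref{lem:admissible} and Theorem~\ref{thm:master}.
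\end{proof}

By the same uniqueness, $H_n$ does not depend on the order of the markings.

\section{Measure for measure}

We now compute all the weights, and make semistability explicit.

\subsection{Test configurations of unmarked curves}
Since $W$ is separated, a test configuration of $Y\in\Gcal_{2,0}$ is determined by its Hodge bundle. This is generated by $\pi^{-a}x_0$ and $\pi^{-b}x_1$, for some basis $x_0,x_1$ of $H^0(\omega_Y)$ and some integers $a,b$. We have $\mu(\lambda)=a+b$. For $q\in Y$, let $w(q)$ be the weight of $\omega$ along the closure of the orbit of $q$.

If $Y$ is a sextic, we take $a\geq b$. We let $\xi\in\PP^1$ be the point $x_0=0$, and $e$ its multiplicity as a root of $f$, with $e=\infty$ for the ribbon.

\begin{lemma}\label{lem:tests}
The test configurations of $Y$ are the following.
\begin{enumerate}
\item[(i)] Both fibres are sextics. Then $(e-2)a+(4-e)b\geq0$, or $f=0$. We have $\mu(\delta_1)=0$, with $w=b$ over $\xi$ and $w=a$ elsewhere.
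\item[(ii)] A sextic degenerates to a dumbbell. Then $e=3$ and $\mu(\delta_1)=-a-b>0$. Either $a\geq0$ and $w$ is as in \textup{(i)}; or $a<0$ and we may take $f=f_3x_0^3x_1^3$. In the second case $w=b$ where $x_0=0$, $w=a$ where $x_1=0$, and $w=0$ elsewhere.
\item[(iii)] Both fibres are dumbbells, and $x_j$ is supported on $E_j$. Then $\mu(\delta_1)=-a-b$, and $w=0$ at the separating node. Either $a\geq0$ and $w=a$ on the rest of $E_0$; or $a<0$, the curve $E_0$ is cuspidal, and $w$ is $a$ at the cusp and $0$ on the rest of $E_0$. The same holds for $b$ and $E_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The change of basis multiplies $f_i$ by $\pi^{(i-2)a+(4-i)b}$, and the exponent is non-decreasing in $i$. This gives (i). Part (iii) is read off from \eqref{eq:action}. For the values of $w$, note that $y$ and $z$ have weight zero, so $w(q)$ is the largest weight of a coordinate that is non-zero at $q$.

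If $e=3$, then $f$ is of the form \eqref{eq:F} with all $c_{1i}=0$. By \eqref{eq:action}, the configurations listed in (ii) exist and have the stated weights. Conversely, suppose that the special fibre is a dumbbell, and use Remark~\ref{rmk:roots}. If $a=b$, then $f$ is itself the cube of a quadratic form with distinct roots. If $a>b$, the leading term $x_0^ex_1^{6-e}$ is such a cube, so $e=3$, and $t$ has order $-a-b$. The change of basis multiplies the mutual distances of the other three roots by $\pi^{a-b}$. So either these roots coincide, or $a-b\geq-a-b$, that is, $a\geq0$.
\end{proof}

\subsection{Levels}
The following terminology is modelled on genus one \cite{Smy,BDP}. The \emph{core} of $X\in\Gcal_{2,n}$ is what remains after removing the nodally attached trees of rational curves. Its \emph{special points} are its markings and the attaching points of these trees. Their number $k$ is the \emph{level} of $X$. Keeping one marking for each special point contracts $X$ to its core. By \eqref{eq:crepant}, the dualising bundle of the core is pulled back from $Y$, so $Y$ is the canonical model of the core.

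A test configuration of $X$ induces one of $Y$, and we regard $w$ as a function on $X$.

\begin{lemma}\label{lem:weight}
If a component $R$ of the core contains a special point with $w<0$, then $w$ takes the same value $w_R$ at all the special points of $R$. We have
\[\mu(H_n)=\sum_{q\text{ special},\ w(q)>0}w(q)+\sum_Rw_R,\]
where the last sum runs over all such components.
\end{lemma}
\begin{proof}
Let $k'$ be the level of the special fibre. Order the markings so that $p_1,\ldots,p_{k'}$ represent its different special points. We use \eqref{eq:N} on the special fibre. The weight of $\psi^{(i)}$ is zero if $p_i$ maps to $p_j$ in $X_j$ for some $j<i$, and otherwise it is $w(p_i)$. The first alternative occurs exactly for $i>k'$. Thus $\mu(H_n)=\sum_{j\leq k'}w(p_j)$.

The special fibre of the family $X_{k'}$ is the core of the special fibre. Every marking maps to a section of $X_{k'}$ through one of the smooth points $p_j(0)$, $j\leq k'$. Hence the general fibre of $X_{k'}$ is the core of $X$, and its special points are the images of the markings.

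The total space of $X_{k'}$ is smooth at $p_j(0)$, with tangent weights $1$ and $-w(p_j)$. If $w(p_j)\geq0$, only one point of the general fibre flows to $p_j(0)$. If $w(p_j)<0$, the attracting set of $p_j(0)$ is open and isomorphic to $\Aaff^2$ \cite{BB}, and it meets the general fibre in an affine line. This line is a component $R$ minus one point. The missing point is singular on the core, which is not $\PP^1$. So the special points flowing to $p_j(0)$ are precisely those on $R$, and the formula follows.
\end{proof}

Suppose that $Y$ is a sextic and $\xi\in\PP^1$. Let $k_\xi$ be the number of special points over $\xi$. Let $l_\xi$ (resp.\ $h_\xi$) be the number of components of the core containing a special point over $\xi$ (resp.\ not over $\xi$). When $e\geq2$, the number $l_\xi$ counts the lines of the core that are contracted to $\xi$.

\begin{theorem}\label{thm:table}
If $Y$ is a sextic, then $X$ is $L(s)$-semistable if and only if the following inequalities hold at every $\xi\in\PP^1$.
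\[
\begin{array}{c|c|l}
e&(a,b)&\text{inequality}\\\hline
\text{any}&(1,1)&k\geq2s\\
0&(2,1)&2k-k_\xi\geq3s\\
1&(3,1)&3k-2k_\xi\geq4s\\
\geq2&(1,0)&k-k_\xi\geq s\\
3&(1,-1)&k-k_\xi\geq l_\xi\\
3&(0,-1)&l_\xi\leq s+1\\
\geq4&(0,-1)&l_\xi\leq s\\
5&(-1,-3)&h_\xi+3l_\xi\leq4s\\
6&(-1,-2)&h_\xi+2l_\xi\leq3s\\
\infty&(-1,-1)&h_\xi+l_\xi\leq2s
\end{array}
\]
If $Y$ is a dumbbell, then $X$ is $L(s)$-semistable if and only if at least $s+1$ special points lie over each $E_j$ minus the separating node, and at most $s+1$ lines of the core are contracted to each cusp.
\end{theorem}
\begin{proof}
We have $\mu(L(s))=\mu(H_n)+\mu(\delta_1)-s(a+b)$. Let $Y$ be a sextic, and fix $\xi$. Leave aside for a moment the second alternative of Lemma~\ref{lem:tests}(ii). The possible pairs $(a,b)$ then form a sector. By Lemmas~\ref{lem:tests} and~\ref{lem:weight}, the weight is linear on the pieces cut out by $a=0$, by $b=0$ and, if $e=3$, by $a+b=0$. The table lists the rays of these pieces, together with the inequality $\mu\geq0$ on each.

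In the remaining alternative, the weight is a positive combination of the quantities $s+1-l_\xi$ at the two cusps, so there is no new condition. For a dumbbell, the weight is the sum of a function of $a$ and a function of $b$. The values $a=\pm1$ and $b=\pm1$ give the stated conditions.
\end{proof}

\begin{corollary}\label{cor:walls}
Let $s_{\max}=n/2$ for $n\neq1$, and $s_{\max}=1/3$ for $n=1$. Then $\oM_{2,n}(s)$ is non-empty if and only if $s\leq s_{\max}$. It changes exactly at those numbers
\[-1,\ 0,\ \tfrac14,\ \tfrac13,\ \tfrac23,\ \tfrac43,\qquad\tfrac j2\quad(j\geq2)\]
that do not exceed $s_{\max}$. At each of them there are open immersions $\oM_{2,n}(s\pm\epsilon)\subset\oM_{2,n}(s)$, which induce projective morphisms
\[\cM_{2,n}(s-\epsilon)\longrightarrow\cM_{2,n}(s)\longleftarrow\cM_{2,n}(s+\epsilon).\]
\end{corollary}
\begin{proof}
The stack is non-empty if and only if it contains the general smooth curve, and the first three rows of the table give $s_{\max}$. Every curve is semistable on a closed interval of values of $s$, possibly empty, and only finitely many intervals occur. This gives the open immersions and the morphisms. At an endpoint, one of the inequalities involving $s$ is an equality.

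If $e=0$ then $k_\xi\leq2$, and if $e=1$ then $k_\xi\leq1$. Equality in the second or third row, together with the first, forces $k\leq2k_\xi$. Similarly $h_\xi\leq1$ if $e=5$, and $h_\xi\leq2$ if $e=6$. Equality in these rows, together with $l_\xi\leq s$, forces $l_\xi\leq h_\xi$. In all four cases $s\in\{0,\frac14,\frac13,\frac23,1,\frac43,2\}$. The other conditions give $s=-1$ or a non-negative half-integer. The value $1/2$ is impossible: if $k=1$ then $s\leq1/3$ by rows two to four, and a tailed ribbon with a marking has $s\geq1$.

Conversely, each listed value is the right endpoint for some curve. For $-1$, take an unmarked elliptic tail. For $0$, take a nodal sextic with all the markings over its node. For $\frac14,\frac13,\frac23,\frac43$ and $\frac j2$, take a smooth core whose special points are, respectively, a Weierstrass point, a general point, a conjugate pair, a conjugate pair and a general point, and $j$ general points.
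\end{proof}

\begin{remark}\label{rmk:ribbons}
Let $n\geq4$ and $1<s<2$. Take the ribbon with two lines attached at different points, each carrying at least two markings. All the inequalities are strict, so this non-reduced curve is a closed point of $\oM_{2,n}(s)$.

Ribbons are also needed as test objects. Take $n=1$ and $f=x_0^6$, with the marking over the singular point, so that $X$ has a $D_6$ singularity. By Lemma~\ref{lem:tests}, its test configurations with reduced special fibre are the multiples of $(2,1)$ at a point with $e=0$, and of $(-1,-2)$ at the point with $e=6$. Their weights are multiples of $2-3s$. Hence $X$ is semistable \emph{among reduced curves} at $s=2/3$, although $\cM_{2,1}(2/3)$ is empty. So \cite[Question 1.1]{TV} has a negative answer for $(g,n,\alpha)=(2,1,17/28)$.

The stack $\Vcal_n$ contains other non-reduced curves, such as double structures on curves of genus one. We do not need them, and we test semistability in $\Gcal_{2,n}$ only.
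\end{remark}

\section{All's well that ends canonical}

Let $\mathcal C_n$ be the $n$-th fibre power of the universal curve over $\Gcal_{2,0}$. It parametrises sextics and dumbbells with $n$ arbitrary points.

\begin{theorem}\label{thm:canonical}
Let $n\geq15$. The canonical model of $\cM_{2,n}$ is the good moduli space of the open substack of $\mathcal C_n$ consisting of the following pointed curves.
\begin{enumerate}
\item[(i)] Sextics with $f\neq0$, such that the number of points over each $\xi\in\PP^1$ of multiplicity $e$ is at most
\[
\begin{array}{c|ccccccc}
e&0&1&2&3&4&5&6\\\hline
\text{bound}&2n-21&\frac{3n}2-14&n-7&\min\{9,\frac n2\}&7&14-\frac n2&21-n
\end{array}
\]
A negative bound means that roots of that multiplicity are forbidden.
\item[(ii)] Dumbbells with at least nine points on each $E_j$ minus the separating node, and at most nine points at each cusp.
\end{enumerate}
\end{theorem}

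We first check that the singularities of $\cM_{2,n}$ impose no conditions on pluricanonical forms. The method is that of Harris and Mumford \cite{HM}; see \cite{BM} for an analogous result on Hurwitz spaces.

\begin{lemma}\label{lem:extension}
Let $n\geq2$, and let $\widetilde M\to\cM_{2,n}$ be a resolution. Then $H^0(\widetilde M,mK)=H^0(\oM_{2,n},mK)$ for all $m>0$.
\end{lemma}
\begin{proof}
Forms on $\widetilde M$ pull back to the smooth stack. Conversely, let $\eta$ be a form on the stack, and let $D\subset\widetilde M$ be a prime divisor, with valuation $v$. Near a general point of $D$, the map lifts to the stack after extracting a $d$-th root of an equation of $D$; take $d$ minimal. If $d=1$, then $\eta$ has no pole along $D$.

Otherwise, a generator of the Galois group acts on the corresponding stable curve $X$ by an automorphism $\gamma$ of order $d$. It acts faithfully on $Y$ as well. Choose coordinates $u_i$ on the deformation space of $X$ which are eigenvectors, with eigenvalues $\exp(2\pi\sqrt{-1}\,\epsilon_i)$ and \emph{exponents} $0\leq\epsilon_i<1$. Put $\age(\gamma)=\sum\epsilon_i$. Since $v(u_i)\geq\epsilon_i$, a form $\eta=\phi\cdot(\bigwedge du_i)^m$ satisfies the Reid--Tai estimate
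\[\operatorname{ord}_D(\eta)\geq v(\phi)+m(\age(\gamma)-1).\]
We must show that $\age(\gamma)+v(\phi)/m\geq1$.

\step{Adding markings}
We compute the age on $\oM_2$ first, and then add the markings one at a time. A marking at a smooth point adds the exponent of its cotangent line. At a node, the smoothing parameter is replaced by two coordinates, of which it is the product, or the difference of squares if the branches are exchanged. So the age never decreases. It increases by at least $1/2$ at an isolated fixed point near which $\gamma$ is an involution.

\step{Sextics}
Let $d'$ be the order of $\gamma$ on $\PP^1$. If $d'=1$, then $\gamma$ is the hyperelliptic involution. It acts by $-1$ on $H^0(\omega)$, so its fixed points on $Y$ and on $X_1$ are isolated. The first two markings then contribute at least $1$.

If $d'\geq2$, then $d'\leq6$, because $Y$ is stable. The tangent space of $\oM_2$ is $\Aaff^7/\mathfrak{gl}_2$. So the age on $\oM_2$ is $\sum_i\{ji/d'\}-1$, where $j$ is prime to $d'$, the index $i$ runs over seven consecutive integers, and braces denote fractional parts. For $d'=3,4,5,6$ the sum is at least $2,\frac94,2,\frac52$ respectively, and we are done. For $d'=2$ the age is $1$ or $1/2$. In the latter case $f$ is even in suitable coordinates, and $\gamma$ is an involution with isolated fixed points. The first marking supplies the missing $1/2$.

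\step{Dumbbells without unmarked elliptic tails}
Here each $E_j$ minus the separating node receives a marking, so $\gamma$ preserves it and fixes a point on it. If $\gamma$ is non-trivial on $E_j$, it therefore has order $2$, $3$ or $4$ there. Let $\epsilon_j$ be its exponent on the differential of $E_j$. The modulus of $E_j$ and the marking contribute $\{2\epsilon_j\}+\epsilon_j\geq1/2$. We are done if $\gamma$ is non-trivial on both components. If it is non-trivial on $E_j$ only, the separating node contributes a further $\epsilon_j$, and $\{2\epsilon_j\}+2\epsilon_j\geq1$ since $\epsilon_j\geq1/4$.

\step{Unmarked elliptic tails}
Their divisor is swept out by pencils of plane cubics, on which it has degree $-1$, while $K$ has degree $-9$. Hence $\eta$ vanishes along it to order at least $9m$. Each unmarked elliptic tail of $X$ thus contributes at least $9/d$ to $v(\phi)/m$. An automorphism of a stable dumbbell has order $d\leq8$ or $d=12$, and only the second case needs attention. If $\gamma$ exchanges $E_0$ and $E_1$, there are two such tails, and $18/12\geq1$. Otherwise $\gamma$ has order four on some $E_j$, whose modulus contributes $1/2$ to the age, and $9/12+1/2\geq1$.
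\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:canonical}]
Consider the line bundle $L=\sum\omega_i+2\delta_1-7\lambda$ on $\mathcal C_n$. The stack $\mathcal C_n$ is Gorenstein and regular in codimension one, hence normal. The open substack $\mathcal C_n^\circ$ lying over $\oM_2$ has a complement of codimension two. Let $\rho\colon\oM_{2,n}\to\mathcal C_n^\circ$ be the natural proper birational morphism. By \eqref{eq:relations},
\[K=\rho^*L+\sum_S(|S|-2)\delta_{0,S},\]
and the last sum is effective and $\rho$-exceptional. By Lemma~\ref{lem:extension}, the canonical ring is therefore $\bigoplus_mH^0(\mathcal C_n,mL)$. The bundle $\sum\omega_i$ is admissible, directly from the definition. By Theorem~\ref{thm:master}, the canonical model is the good moduli space of the $L$-semistable locus.

On $\mathcal C_n$ we have $\mu(\sum\omega_i)=\sum w(p_i)$. So the proof of Theorem~\ref{thm:table} applies with $s=7$ and with $s+1$ replaced by $s+2=9$. Now $k=n$, both $k_\xi$ and $l_\xi$ are the number of points over $\xi$, and $h_\xi=n-k_\xi$. The first row of the table holds automatically, and the last one excludes the ribbon. After discarding the inequalities that are redundant for $n\geq15$, the remaining ones are (i) and (ii).
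\end{proof}

\end{document}
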